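\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Separable spanning subgraphs of pseudorandom graphs]{Separable spanning subgraphs of sparse pseudorandom graphs, and a polynomial bandwidth theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the pseudorandomness needed to force a bounded degree spanning subgraph with small separators is governed by its chromatic number, and not by its maximum degree. An $n$-vertex $(p,\lambda)$-bijumbled graph with minimum degree $\Omega(pn)$ and $\lambda\le\eps p^{r-1/2}n$ contains every $r$-colourable $n$-vertex graph of maximum degree $\Delta$ and bandwidth at most $(p/2)^Cn$. Only $C$ depends on $\Delta$. The condition on $\lambda$ is best possible, up to the value of $\eps$, for $r=3$ and $r=4$. In particular, for $p\ge n^{-c}$ the correct order of $\lambda$ for containing all bounded degree planar graphs is $p^{7/2}n$. For bipartite graphs $\lambda\le\eps pn$ suffices, and in a regular host so does any fixed spectral gap.

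These results follow from one embedding theorem, whose proof avoids the regularity and blow-up lemmas and loses only polynomial factors. It also gives the bandwidth theorem of B\"ottcher, Schacht and Taraz with a polynomial dependence: minimum degree $(1-1/r+\gamma)n$ suffices for bandwidth $\gamma^Cn$.
\end{abstract}

\maketitle

\section{Introduction}

A graph is called pseudorandom when its edges are spread about as evenly as those of a random graph. The quantitative study of this property goes back to Thomason~\cite{Th}. We call a graph $G$ \emph{$(p,\lambda)$-bijumbled}, where $0<p\le1$, if
\begin{equation}\label{eq:jumbled}
\bigl|e(A,B)-p|A||B|\bigr|\le\lambda\sqrt{|A||B|}\qquad\text{for all }A,B\subseteq V(G).
\end{equation}
Here $e(A,B)$ counts the adjacent pairs in $A\times B$. The standard examples, with $p=d/n$, are the $(n,d,\lambda)$-graphs: $d$-regular graphs on $n$ vertices whose nontrivial eigenvalues lie in $[-\lambda,\lambda]$. See~\cite{KS} for a survey.

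A central problem is to decide how small $\lambda$ must be for $G$ to contain a given spanning graph $H$, assuming that $G$ has minimum degree $\Omega(pn)$. Krivelevich, Sudakov and Szab\'o~\cite{KSS} conjectured that $\lambda\le\eps p^2n$ forces a triangle-factor in an $(n,d,\lambda)$-graph. Nenadov~\cite{Ne} proved this up to a logarithmic factor, and Han, Kohayakawa, Morris and Person~\cite{HKMP} extended his result to all graphs of maximum degree two. Morris~\cite{Mo} then removed the logarithm, and showed that $\lambda\le\eps p^{r-1}n$ forces a $K_r$-factor. For Hamilton cycles, Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS} proved that $\lambda\le\eps d$ suffices. When $d$ is at least polylogarithmic, any fixed gap between $\lambda/d$ and $1$ is enough~\cite{BJ,Mu}. Bounded degree trees are treated in~\cite{HMMP}.

Much less is known about large families of graphs $H$. Allen, B\"ottcher, H\`an, Kohayakawa and Person~\cite{ABHKP17} found the square of a Hamilton cycle when $\lambda\le\eps p^{5/2}n$, and higher powers under stronger conditions. Their sparse blow-up lemma~\cite{ABHKP16} embeds all graphs of maximum degree $\Delta$ when $\lambda\le\eps p^{\max\{4,(3\Delta+1)/2\}}n$, and the sparse bandwidth theorem of~\cite{ABET} needs the same condition. In all these results the exponent of $p$ grows with $\Delta$, even if $H$ is planar, or bipartite, or a disjoint union of copies of one graph.

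In dense graphs the relevant parameter is the chromatic number. This was shown for $F$-factors by Alon and Yuster~\cite{AY}, and for bounded degree graphs of sublinear bandwidth by B\"ottcher, Schacht and Taraz~\cite{BST}. We prove that the chromatic number also controls the pseudorandomness that is needed.

Call an $n$-vertex graph \emph{$\eta$-separable} if deleting some set of at most $\eta n$ vertices leaves components with at most $\eta n$ vertices each (compare~\cite{Cs,BPTW}). Let $\cH(n,r,\Delta,\eta)$ be the family of $r$-colourable $\eta$-separable graphs on $n$ vertices with maximum degree at most $\Delta$. A graph has \emph{bandwidth} at most $w$ if its vertices can be numbered so that the ends of every edge differ by at most $w$. If $1\le w\le\eta^2n/2$, then such a graph is $\eta$-separable.

\begin{theorem}\label{thm:main}
For all $r\ge3$ and $\delta\in(0,1]$ there is $\eps>0$ such that for every $\Delta$ there is $C$ with the following property. If $G$ is an $n$-vertex $(p,\lambda)$-bijumbled graph with
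\[
\lambda\le\eps p^{r-1/2}n\qquad\text{and}\qquad\delta(G)\ge\delta pn,
\]
then $G$ contains every member of $\cH(n,r,\Delta,(p/2)^C)$.
\end{theorem}

Suppose that $p\ge n^{-c}$ for a small $c=c(r,\delta,\Delta)>0$ and that $n$ is large. Then Theorem~\ref{thm:main} gives an $F$-factor for every fixed $r$-colourable $F$ with $\Delta(F)\le\Delta$ and $v(F)\mid n$. Planar graphs are $4$-colourable and $O(n^{-1/3})$-separable~\cite{LT}, so $\lambda\le\eps p^{7/2}n$ forces all planar graphs of maximum degree at most $\Delta$. Neither separability nor a polynomial lower bound on $p$ can be dispensed with; see Section~\ref{sec:concl}. Particular graphs, such as clique-factors, appear under weaker conditions. For the whole family, however, the exponent is correct when $r\le4$.

\begin{proposition}\label{prop:sharp}
Let $r\in\{3,4\}$. For arbitrarily small $p>0$ and all $n\ge n_0(p)$ there is an $n$-vertex $(p,O(p^{r-1/2}n))$-bijumbled graph of minimum degree at least $pn/3$ with the following property. It contains neither a factor of the complete $r$-partite graph $K_{2,\dots,2}$ nor the $(r-1)$st power of a Hamilton path.
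\end{proposition}

The cube of a path is planar, so the exponent $7/2$ for planar graphs is sharp.

For bipartite $H$ a mild form of expansion is enough. Write $\vol(A)=e(A,V(G))$. For $g\in(0,1]$, call an $n$-vertex graph \emph{$g$-robust} if
\[
e(A,B)\ge g\min\{\vol(A),\vol(B)\}\qquad\text{whenever }|A|+|B|\ge n.
\]

\begin{theorem}\label{thm:bip}
For all $g\in(0,1]$ and $\Delta$ there is $C$ such that every $g$-robust $n$-vertex graph of minimum degree at least $pn>0$ contains every member of $\cH(n,2,\Delta,(p/2)^C)$.
\end{theorem}

By Fact~\ref{fact:robust}, this applies to bijumbled graphs with $\delta(G)\ge\delta pn$ and $\lambda\le\delta pn/16$. A disjoint union of cliques shows that this order of $\lambda$ is optimal. The theorem also applies to $(n,d,\lambda)$-graphs with $\lambda\le(1-2g)d$, and to spanning subgraphs of $(n,d,gd)$-graphs with minimum degree at least $(1/2+2g)d$. For constant $p$, a result of this kind is due to Knox and Treglown~\cite{KT}.

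The method also says something about dense graphs. The bandwidth theorem~\cite{BST} embeds graphs of bandwidth $\beta n$ when $\delta(G)\ge(1-1/r+\gamma)n$. Its proof uses the regularity lemma, which makes $1/\beta$ of tower type in $1/\gamma$. We obtain a polynomial dependence, which to our knowledge is new.

\begin{theorem}\label{thm:dense}
For all $r\ge2$ and $\Delta$ there is $C$ such that, for $0<\gamma\le1/r$, every $n$-vertex graph of minimum degree at least $(1-1/r+\gamma)n$ contains every member of $\cH(n,r,\Delta,\gamma^C)$.
\end{theorem}

Here $\gamma$ may depend on $n$. For instance, for large $n$, minimum degree $3n/4+n^{1-c}$ forces all $n$-vertex planar graphs of maximum degree at most $\Delta$.

\subsection{Proof method}
The exponents in earlier work grow with $\Delta$ because the proofs control the edges between common neighbourhoods of about $\Delta$ vertices. Our hypothesis says nothing about sets that small. We use pseudorandomness only to find a family of $r$-cliques that has fractional factors and is well connected. Conditions of these two kinds underlie the Hamilton frameworks of Lang and Sanhueza-Matamala~\cite{LS} for dense graphs.

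From this family we build a homomorphism $H\to G$ that sends the bulk of each piece of $H$ to a single random clique. We then move the vertices of $H$ to distinct places, one colour class at a time. The current position of a vertex lies in its own set of candidates, and a random vertex is unlikely to lie in a small set. Hence the candidate sets are large. This is the principle behind dependent random choice, and we avoid bad tuples in the manner of~\cite{Co,CFS,FS}. Those arguments fill only a small part of the host. Our main new step, in Lemmas~\ref{lem:fair} and~\ref{lem:hall}, is that the same principle yields an approximate Hall condition, so that almost all of $G$ can be filled.

The last few vertices are placed by absorption~\cite{RRS}, through sequences of exchanges in the spirit of Lo and Markstr\"om~\cite{LM}.

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:bip} and~\ref{thm:dense}}

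Fix $r\ge2$ and a graph $G$ with vertex set $V$ of size $n$. From now on a \emph{clique} is an ordered $r$-tuple $K=(k_1,\dots,k_r)$ of pairwise adjacent vertices. Let $\cK$ be a family of cliques. A \emph{move} is an unordered pair of members of $\cK$ that differ in exactly one position. A \emph{chain} of length $\ell$ is a sequence $K_0,\dots,K_\ell$ in $\cK$ in which consecutive terms are equal or form a move.

\begin{definition}
The family $\cK$ is an \emph{$\alpha$-frame} if the following hold.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} For every $W\subseteq V$ with $|W|\ge(1-\alpha)n$ there is a probability measure on $\cK\cap W^r$ under which every clique has probability at most $\alpha^{-1}n^{-r}$ and each of the $r$ entries is uniformly distributed on $W$.
\item\label{F2} For every set $\cF$ of moves, all but at most $\alpha^{-1}|\cF|n^{r-1}$ pairs in $\cK^2$ are joined by a chain of length $\lceil\log(1/\alpha)\rceil$ that uses no move of $\cF$.
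\end{enumerate}
\end{definition}

An $\alpha$-frame is also an $\alpha'$-frame for every $\alpha'\le\alpha$. Our results rest on the next two theorems.

\begin{theorem}\label{thm:embed}
For all $r,\Delta\ge2$ there is $M\ge1$ such that, for $0<\alpha\le1/2$, every $n$-vertex graph with an $\alpha$-frame contains every member of $\cH(n,r,\Delta,\alpha^M)$.
\end{theorem}

\begin{theorem}\label{thm:frames}
In each of the following cases $G$ has an $\alpha$-frame, provided that $n\ge1/\alpha$.
\begin{enumerate}[label=$(\roman*)$]
\item $G$ is as in Theorem~\ref{thm:main} with $\eps=\eps(r,\delta)$ small, and $\alpha=(p/2)^{D}$ with $D=D(r,\delta)$ large.
\item $G$ is as in Theorem~\ref{thm:bip}, $r=2$, and $\alpha=(p/2)^{D}$ with $D=D(g)$ large.
\item $G$ is as in Theorem~\ref{thm:dense}, and $\alpha=\gamma^{D}$ with $D=D(r)$ large.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:bip} and~\ref{thm:dense}]
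We may assume $\Delta\ge2$. Take $C=DM$. If there is any $\alpha^M$-separable graph on $n$ vertices, then $\alpha^Mn\ge1$. So Theorem~\ref{thm:frames} supplies an $\alpha$-frame, and Theorem~\ref{thm:embed} applies.
\end{proof}

\subsection{Structure of the paper}
Section~\ref{sec:aux} contains some short lemmas. Theorems~\ref{thm:embed} and~\ref{thm:frames} are proved in Sections~\ref{sec:embed} and~\ref{sec:frames}, and Proposition~\ref{prop:sharp} in Section~\ref{sec:sharp}.

For a set or tuple $Q$ of vertices of $G$, we write $N(Q)$ for its \emph{common} neighbourhood, with $N(\emptyset)=V$. The closed neighbourhood of $x$ in $H$ is $N_H[x]$. The \emph{density} of a subset of $V^t$ is its size divided by $n^t$. Logarithms are natural.

\section{Auxiliary results}\label{sec:aux}

Besides Chernoff's bound we use Hoeffding's inequality: a sum of independent variables with values in $[0,a_i]$ exceeds its mean by $t$ with probability at most $\exp(-2t^2/\sum a_i^2)$, and likewise for the lower tail.

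\subsection{Edge distribution}

\begin{fact}\label{fact:deg}
Let $G$ be $(p,\lambda)$-bijumbled and let $U\subseteq V$ be nonempty.
\begin{enumerate}[label=$(\roman*)$]
\item At most $4\lambda^2/(p^2|U|)$ vertices have fewer than $p|U|/2$ neighbours in $U$.
\item If $|U|\le\delta n/4$, then at most $16\lambda^2|U|/(\delta pn)^2$ vertices have at least $\delta pn/2$ neighbours in $U$.
\end{enumerate}
\end{fact}

\begin{proof}
Let $A$ be the set in question. By~\eqref{eq:jumbled}, $\lambda\sqrt{|A||U|}$ is at least $p|A||U|/2$ in the first case and at least $\delta pn|A|/4$ in the second.
\end{proof}

\begin{fact}\label{fact:robust}
A $(p,\delta pn/16)$-bijumbled graph of minimum degree at least $\delta pn$ is $\frac18$-robust. An $(n,d,(1-2g)d)$-graph is $g$-robust. So is every spanning subgraph of an $(n,d,gd)$-graph with minimum degree at least $(1/2+2g)d$.
\end{fact}

\begin{proof}
Let $|A|+|B|\ge n$ and $|A|\le|B|$, so that $|V\setminus B|\le\min\{|A|,n/2\}$. Consider the first statement. If $|A|\le\delta n/4$, then $e(A,V\setminus B)\le\delta pn|A|/2\le\vol(A)/2$. Otherwise $e(A,B)\ge pn|A|/4$ and $\vol(A)\le2pn|A|$.

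For the second, the expander mixing lemma with $\lambda=(1-2g)d$ gives
\[
e(A,B)\ge\frac dn|A||B|-\frac\lambda n\sqrt{|A|(n-|A|)|B|(n-|B|)}\ge\frac{d-\lambda}n|A||B|\ge gd|A|.
\]
For the third, $e(A,V\setminus B)\le(1/2+g)d|A|$, and so $e(A,B)\ge gd|A|$.
\end{proof}

\subsection{Recognising frames}
Fractional clique-factors in pseudorandom graphs were first obtained in~\cite{KSS}, through linear programming duality. We use duality in the following form.

\begin{lemma}\label{lem:order}
Let $\cK$ be closed under permuting entries, and let $W\subseteq V$. Suppose that for every ordering of $W$ there is a probability measure on $\cK\cap W^r$, with all probabilities at most $\alpha^{-1}n^{-r}$, such that for each $h\le|W|$ the expected number of entries among the first $h$ vertices is at least $rh/|W|$. Then the conclusion of~\ref{F1} holds for $W$.
\end{lemma}

\begin{proof}
For a measure $\mu$ obeying the bound on probabilities, let $f_\mu(v)$ be the probability that $v$ is an entry. The vectors $f_\mu$ form a compact convex set. Suppose that it misses the constant vector $r/|W|$. Then some $w\colon W\to\mathbb R$ satisfies $\sum_vw(v)(f_\mu(v)-r/|W|)<0$ for all $\mu$. Order $W$ by decreasing $w$. For the measure given by the hypothesis, summation by parts shows that this sum is nonnegative, a contradiction. So some $f_\mu$ is constant, and it remains to permute the entries at random.
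\end{proof}

A \emph{pattern} of length $L$ is a sequence of $L+1$ $r$-tuples of symbols from $k_1,\dots,k_r$, $k_1',\dots,k_r'$, $w_1,\dots,w_m$. It starts with $(k_1,\dots,k_r)$ and ends with $(k_1',\dots,k_r')$, and each step replaces one symbol by a symbol not currently in the tuple.

\begin{lemma}\label{lem:pattern}
Fix a pattern of length $L$. Suppose that for all $K,K'\in\cK$, at least $\tau n^m$ choices of $(w_1,\dots,w_m)\in V^m$ turn it into a chain from $K$ to $K'$. Then~\ref{F2} holds for $\alpha\le\min\{e^{-L},\tau/(2L)\}$.
\end{lemma}

\begin{proof}
Each step involves $r+1$ distinct symbols. So at most $2L|\cF|n^{m+r-1}$ assignments of all $m+2r$ symbols give a chain that uses a move of $\cF$. A pair that is not joined by a chain avoiding $\cF$ accounts for at least $\tau n^m$ of them.
\end{proof}

\subsection{Exchanging vertices}
For $v\in V$ and $B\subseteq V$ let
\[
\cK(v,B)=\{K\in\cK: k_1,\dots,k_{r-1}\in N(v)\text{ and }k_r\in B\}.
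\]

\begin{lemma}\label{lem:layers}
Let $\cK$ be an $\alpha$-frame, with $\alpha\le1/10$ and $n\ge4$. Let $B_0\subseteq V$ have size at least $\beta n>0$, and put
\[
B_{j+1}=B_j\cup\{v:|\cK(v,B_j)|\ge\alpha^3\beta n^r/2\}.
\]
Then $B_j=V$ for some $j\le\alpha^{-7}$.
\end{lemma}

\begin{proof}
By~\ref{F1}, every vertex is the last entry of at least $\alpha n^{r-1}$ members of $\cK$. Given $B\subseteq V$, let $\cF$ consist of the moves that exchange a last entry in $B$ for one outside $B$. At least $\alpha^2|B|(n-|B|)n^{2r-2}$ pairs cannot be joined without using $\cF$. Hence~\ref{F2} gives
\begin{equation}\label{eq:cut}
\sum_{v\notin B}|\cK(v,B)|\ge|\cF|\ge\alpha^3|B|(n-|B|)n^{r-1}.
\end{equation}
Each summand is at most $|B|n^{r-1}$, so $|B_{j+1}\setminus B_j|\ge\alpha^3(n-|B_j|)/2$. After at most $8\alpha^{-6}+1$ steps we have $n-|B_j|\le\alpha^3n/4$. For any remaining vertex $v$, \eqref{eq:cut} with $B=V\setminus\{v\}$ then gives $|\cK(v,B_j)|\ge\alpha^3n^r/2$.
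\end{proof}

A \emph{box} in a set $\mathcal A\subseteq V^r$ is a tuple $\bu=(u_{a,m}:1\le a\le r,\ 0\le m\le\Delta)$ of vertices such that $(u_{1,m_1},\dots,u_{r,m_r})\in\mathcal A$ for all $m_1,\dots,m_r$. Applying Jensen's inequality once in each coordinate gives the following standard bound, which goes back to Erd\H os~\cite{Er}.

\begin{fact}\label{fact:box}
If $\mathcal A\subseteq V^r$ has density $\theta$, then the boxes in $\mathcal A$ have density at least $\theta^{(\Delta+1)^r}$ in $V^{r(\Delta+1)}$.
\end{fact}

\section{Proof of Theorem~\ref{thm:embed}}\label{sec:embed}

Let $\cK$ be an $\alpha$-frame in $G$. Replacing $\alpha$ by a fixed power, we may assume that it is sufficiently small in terms of $r$ and $\Delta$. Put $\ell=\lceil\log(1/\alpha)\rceil$ and $b=100(\Delta+1)^r$. Define
\[
\alpha,\ \beta,\ \rho,\ \xi_1,\ \dots,\ \xi_r,\ \sigma,\ \zeta,\ \xi_{r+1},\ \dots,\ \xi_{2r},\ \eta
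\]
by letting each term be the $b$th power of the one before. It suffices to embed an arbitrary $H\in\cH(n,r,\Delta,\eta)$. Since $n\ge1/\eta$, the number $n$ is large and $\eta^{1/2}n\ge\sqrt n$.

\subsection{Preparing $H$}
Fix a proper colouring $c\colon V(H)\to[r]$ and a set $S$ witnessing separability. Let $H_1$ be the union of $S$ and the vertex sets of some components of $H-S$, of total size between $\sigma n/2$ and $\sigma n$. Let $H_2=V(H)\setminus H_1$.

A ball of radius $10\ell$ in $H$ has at most $\Delta^{10\ell+1}\le1/\beta$ vertices. We can therefore greedily choose a set $X'\subseteq H_1$ of $\lceil\sigma^2n\rceil$ vertices of one colour, at distance more than $10\ell$ from each other and from $S$. Rename the colours so that this colour is $r$.

The \emph{level} $i(x)$ of a vertex $x$ is $c(x)$ if $x\in H_1$, and $r+c(x)$ if $x\in H_2$. Adjacent vertices have different levels. Partition $H_2$ into $q=r(\Delta^2+1)$ monochromatic classes $Y_1,\dots,Y_q$, listed in order of nondecreasing level, so that no two vertices of a class have a common neighbour.

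\subsection{Typical sets}
For $u\in V$, sets $Q,A\subseteq V$, an integer $j\ge0$ and $\xi>0$, let
\[
\cB_j(u,Q,A,\xi)=\bigl\{\bv\in V^j:\ u\in N(Q\cup\bv)\cap A\ \text{ and }\ |N(Q\cup\bv)\cap A|<\xi n\bigr\}.
\]
A given $\bv$ lies in this set for fewer than $\xi n$ vertices $u$. Thus
\begin{equation}\label{eq:double}
\sum_{u\in V}|\cB_j(u,Q,A,\xi)|\le\xi n^{j+1}.
\end{equation}
Call a set $T\subseteq V$ \emph{$i$-typical} if
\[
|\cB_j(u,Q,V,\xi_h)|\le\xi_h^{1/2}n^j\qquad\text{for all }u\in T,\ Q\subseteq T\setminus\{u\},\ 0\le j\le\Delta,\ i\le h\le2r.
\]
This property passes to subsets. A tuple or a move is $i$-typical if the set of its vertices is. By~\eqref{eq:double}, for fixed $Q$, $j$ and $h$ the inequality fails for at most $\xi_h^{1/2}n$ vertices $u$. So for $t\le r(\Delta+1)$, the tuples in $V^t$ that are not $i$-typical have density at most $\xi_i^{1/3}$.

In particular, at most $r\xi_i^{1/3}n^{r+1}$ moves are not $i$-typical. Apply~\ref{F2} to this set of moves, and note that $|\cK|\ge\alpha n^r$ by~\ref{F1}. Markov's inequality gives a $1$-typical clique $K^*\in\cK$ such that, for both $i=1$ and $i=r+1$,
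\begin{equation}\label{eq:reach}
\text{all but at most $\xi_i^{1/4}n^r$ members of $\cK$ are \emph{$i$-reachable}.}
\end{equation}
Here $K$ is $i$-reachable if there is a chain $K^*=K_0,\dots,K_\ell=K$ all of whose moves are $i$-typical. We fix such a chain for each $i$-reachable $K$.

\subsection{From a homomorphism to an embedding}\label{sec:rule}
We shall define a homomorphism $\psi\colon H\to G$ and a set of \emph{pinned} vertices of $H$ such that
\begin{equation}\label{eq:psi}
\psi(N_H[x])\text{ is $i(x)$-typical for every unpinned vertex }x.
\end{equation}
We set $\varphi=\psi$ on the pinned vertices. The other values of $\varphi$ are chosen in order of nondecreasing level, as follows.

For an unpinned vertex $x$, let $y_1,\dots,y_j$ be its \emph{predecessors}: its unpinned neighbours of lower level, in the order in which they are treated. Let $Q_x$ be the image under $\psi$ of its other neighbours. We always choose $\varphi(x)$ from the candidate set
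\[
C(x)=N\bigl(Q_x\cup\{\varphi(y_1),\dots,\varphi(y_j)\}\bigr).
\]
This makes $\varphi$ a homomorphism. Moreover $\psi(x)\in Q_{y_h}$ for each $h$, and hence
\begin{equation}\label{eq:self}
\psi(x)\in C(x).
\end{equation}

Put $\cB_x=\cB_j(\psi(x),Q_x,V,\xi_{i(x)})$. When $y_1,\dots,y_h$ have been treated, we require that
\begin{equation}\label{eq:inv}
\text{at most $\xi_{i(x)}^{1/2-h/(4\Delta)}n^{j-h}$ tuples of $\cB_x$ begin with $\varphi(y_1),\dots,\varphi(y_h)$.}
\end{equation}
For $h=0$ this follows from~\eqref{eq:psi}. When a vertex $y$ is about to be treated, call $v\in V$ \emph{safe} for $y$ if setting $\varphi(y)=v$ preserves~\eqref{eq:inv} for all $x$.

\begin{lemma}\label{lem:safe}
Suppose that all choices so far were safe and that $y$, of level $i$, is about to be treated. Then $|C(y)|\ge\xi_in$, and at most $\xi_i^{16}n$ vertices are unsafe for $y$.
\end{lemma}

\begin{proof}
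By~\eqref{eq:inv} for $y$ with $h=j$, the tuple of images of the predecessors of $y$ is not in $\cB_y$. Together with~\eqref{eq:self} this gives $|C(y)|\ge\xi_in$. The vertex $y$ is a predecessor of at most $\Delta$ vertices $x$. By Markov's inequality each of them makes at most $\xi_{i(x)}^{1/(4\Delta)}n\le\xi_i^{b/(4\Delta)}n$ vertices unsafe.
\end{proof}

The map $\psi$ will be built from chains. We say that $x$ \emph{follows} a clique $K$ if $\psi(x)$ is the entry of $K$ in position $c(x)$. If two adjacent vertices follow the same clique, or two cliques that form a move, then their images are adjacent. Indeed, their colours differ, so both images lie in one of the two cliques. Put
\[
f(d)=\min\{\ell,\lfloor d/4\rfloor\},\qquad f(\infty)=\ell.
\]
Every vertex within distance $3$ of $S$ will follow $K^*$. Hence $\cB_x$ is known in advance for each $x\in H_2$ with a neighbour in $H_1$. This lets us treat $H_1$ before defining the rest of $\psi$.

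\subsection{The absorbing structure}
First choose disjoint sets $R_1,\dots,R_q\subseteq V$ by placing each vertex independently in each one with probability $\zeta^2$. Let $R$ be their union. By Chernoff's bound we may fix an outcome with $|R|\le2q\zeta^2n$ and
\begin{equation}\label{eq:reserve}
|N(Q)\cap R_s|\ge\zeta^2|N(Q)|/2\quad\text{whenever }s\in[q],\ |Q|\le\Delta\text{ and }|N(Q)|\ge\xi_{2r}n.
\end{equation}

For a box $\bu$ in $\cK$, let $C(\bu)$ be the common neighbourhood of the entries $u_{a,m}$ with $a<r$. Call $\bu$ \emph{usable} if it is $1$-typical and its \emph{base} $(u_{1,0},\dots,u_{r,0})$ is $1$-reachable. The boxes that are not usable have density at most $\xi_1^{1/3}+\xi_1^{1/4}\le\rho$. We consider two kinds of sets of usable boxes, and call them \emph{demands}.
\begin{itemize}
\item $\cD_0$ is the set of usable boxes with $|C(\bu)|\ge\beta n$.
\item For each $\bu\in\cD_0$, let $B_0=C(\bu),B_1,\dots$ be the sets from Lemma~\ref{lem:layers}. For each $j$ and each $v\in B_{j+1}\setminus B_j$, let $\cD(v,B_j)$ be the set of usable boxes in $\cK(v,B_j)$.
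\end{itemize}
There are at most $n^{r(\Delta+1)+1}+1$ demands, and each has density at least $\rho$. For the second kind, Fact~\ref{fact:box} gives the lower bound $\beta^{2(\Delta+1)^r}-\rho$. For the first, note that $u_{r,0}\in C(\bu)$, so the boxes with $|C(\bu)|<\beta n$ have density at most $\beta$. This gives the lower bound $\alpha^{(\Delta+1)^r}-\beta-\rho$.

Give each $x\in X'$ an independent uniformly random tuple $\bu_x\in V^{r(\Delta+1)}$. By Chernoff's bound, with probability at least $3/4$ every demand contains $\bu_x$ for at least $\rho|X'|/2$ vertices $x$. Discard $x$ if some entry of $\bu_x$ lies in $R$ or occurs a second time among all the chosen entries. The expected number of discarded vertices is at most $\sigma|X'|$. Also discard $x$ if $\bu_x$ is not a usable box. Let $X$ be the set that remains. By Markov's inequality we may fix an outcome in which
\begin{equation}\label{eq:demand}
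\text{every demand contains $\bu_x$ for at least $\sigma^3n$ vertices $x\in X$.}
\end{equation}

The pinned vertices are those of $X$ and their neighbours. For $x\in X$, write $\bu_x=(u_{a,m})$, and let $K_0,\dots,K_\ell$ be the chain of $1$-typical moves from $K^*$ to its base. We define $\psi$ near $x$ as follows.
\begin{itemize}
\item Set $\psi(x)=u_{r,1}$.
\item The neighbours of $x$ of colour $a$ go to distinct vertices among $u_{a,1},\dots,u_{a,\Delta}$.
\item A vertex at distance $d$ from $x$, where $2\le d\le4\ell$, follows $K_{\ell-f(d)}$.
\end{itemize}
All other vertices of $H_1$ follow $K^*$. By the spacing of $X'$, this defines a homomorphism on $H_1$, and it is injective on the pinned vertices. The closed neighbourhood of an unpinned vertex of $H_1$ is mapped into a usable box, a $1$-typical move, or $K^*$. So~\eqref{eq:psi} holds on $H_1$.

Now treat the unpinned vertices of $H_1$, each time choosing a safe candidate outside $R$ that is not yet in the image of $\varphi$. Lemma~\ref{lem:safe} allows this, since $|H_1|+|R|\le3\sigma n<\xi_rn/2$.

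Finally, choose a set $X_0$ of $\lceil\zeta n\rceil$ vertices $x\in X$ with $\bu_x\in\cD_0$, and erase the values of $\varphi$ on $X_0$. All neighbours of these vertices are pinned, so no candidate set changes.

\subsection{Embedding $H_2$}
Let $W=V\setminus(R\cup\varphi(H_1\setminus X_0))$. Then
\[
|W|\ge|H_2|+\zeta n/2\ge(1-\alpha)n.
\]
Take the measure that~\ref{F1} gives for $W$, and condition on the clique being $(r+1)$-reachable. By~\eqref{eq:reach} this event has probability at least $1-\zeta/4$. The resulting measure $\mu$ on $\cK\cap W^r$ satisfies
\begin{equation}\label{eq:mu}
\mu(K)\le2\alpha^{-1}n^{-r}\qquad\text{and}\qquad\mu(k_a=v)\le1/|H_2|
\end{equation}
for all $K$, $a$ and $v$. We make the following independent random choices.
\begin{itemize}
\item Each component $T$ of $H[H_2]$ receives a clique $K_T$ with law $\mu$.
\item Each vertex of $W$ joins one of the sets $W_1,\dots,W_q$, choosing $W_s$ with probability $|Y_s|/|H_2|$.
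\item Each $x\in H_2$ receives two lists $L(x)$ and $L'(x)$. Each list consists of $\lceil\xi_{i(x)}^{-20}\rceil$ independent uniform vertices of $V$.
\end{itemize}
For a component $T$, let $K_0,\dots,K_\ell$ be the chain of $(r+1)$-typical moves from $K^*$ to $K_T$. A vertex of $T$ at distance $d$ from $S$ follows $K_{f(d)}$. This completes the homomorphism $\psi$, and~\eqref{eq:psi} holds for every outcome.

Call $x\in H_2$ \emph{remote} if its distance from $S$ exceeds $4\ell$. Then $N_H[x]$ lies in one component $T$, and all its vertices follow $K_T$. At most $\eta n/\beta$ vertices of $H_2$ are not remote.

We shall embed $Y_1,\dots,Y_q$ in turn, sending $Y_s$ into $W_s\cup R_s$. Almost every vertex will be sent to a member of one of its lists. Fix $s$, let $i$ be the level of $Y_s$, and write $\xi=\xi_i$.

An \emph{option} for a remote vertex $x\in Y_s$ is a tuple $\bv$ obtained by selecting, for each predecessor $y$ of $x$, one entry of $L(y)$ or $L'(y)$. Put $C(x,\bv)=N(Q_x\cup\bv)$. If $i=r+1$, the only option is the empty tuple. Otherwise there are at most $\xi_{i-1}^{-21\Delta}$ options. In either case there are at most $1/\xi$.

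Say that a set $U\subseteq V$ \emph{captures} a remote vertex $x\in Y_s$ if some option $\bv$ satisfies
\[
\psi(x)\in C(x,\bv)\qquad\text{and}\qquad|C(x,\bv)\setminus U|<\xi^{10}n.
\]
Call $U$ \emph{fair} if it captures at most $|U\cap W_s|+\xi^5n$ vertices.

Let $k=\lceil\xi^{-16}\rceil$. For a sequence $\bx\in V(H)^k$, let $\cU(\bx)$ be the family of sets formed as follows: choose at most one option $\bv$ for each term $x$ of $\bx$ that is a remote vertex of $Y_s$, and take the union of the sets $C(x,\bv)$. Call $\bx$ \emph{fair} if all members of $\cU(\bx)$ are fair. Let $E_s$ be the event that at least half of all sequences are fair. This event does not depend on the lists of vertices of level $i$ or higher.

\begin{lemma}\label{lem:fair}
The event $E_s$ has probability at least $1-2\eta$.
\end{lemma}

\begin{proof}
First fix a set $U$, and a remote vertex $x\in Y_s$ with $j$ predecessors that lies in the component $T$. If $U$ captures $x$, then either $\psi(x)\in U$ or some option lies in $\cB_j(\psi(x),Q_x,V\setminus U,\xi^{10})$. Now $\psi(x)$ is the entry of $K_T$ in a fixed position, and $Q_x$ consists of the entries in a fixed set of other positions. Each option is uniform in $V^j$ and independent of $K_T$. By~\eqref{eq:double} and~\eqref{eq:mu}, the probability that $U$ captures $x$ is at most
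\[
\frac{|U\cap W|}{|H_2|}+\xi^{-1}\cdot2\alpha^{-1}\xi^{10}\le\frac{|U\cap W|}{|H_2|}+\xi^8.
\]
The sum of these bounds over $x$ is at most $\mathbb E|U\cap W_s|+\xi^8n$.

Now fix $\bx$, and reveal the cliques and lists of the components that meet it. These components have at most $k\eta n\le\xi^6n$ vertices in total. The family $\cU(\bx)$ is now determined, and it has at most $(1+1/\xi)^k\le\exp(\xi^{-18})$ members.

Let $U\in\cU(\bx)$. The numbers of vertices that $U$ captures in the other components are independent, and $\sum_T|T|^2\le\eta n^2$. By Hoeffding's inequality, their sum exceeds its mean by $\xi^6n$ with probability at most $\exp(-2\xi^{12}/\eta)$. As $n\ge1/\eta$, the same bound holds for the probability that $|U\cap W_s|$ falls $\xi^6n$ below its mean. If neither happens, then $U$ is fair, because $\xi^8+3\xi^6\le\xi^5$. Since $\eta\le\xi^b$, the probability that $\bx$ is not fair is at most
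\[
2\exp\bigl(\xi^{-18}-2\xi^{12}/\eta\bigr)\le\eta.
\]
Markov's inequality finishes the proof.
\end{proof}

Call a treated vertex $y\in H_2$ \emph{stray} if $\varphi(y)$ is on neither of its lists. Suppose that $Y_1,\dots,Y_{s-1}$ have been treated with safe choices, with at most $\eta n$ stray vertices in each class, and without looking at the lists of later classes. The candidate sets and the safe vertices for all $x\in Y_s$ are now determined. Choices made within $Y_s$ do not alter them, since no two vertices of $Y_s$ are adjacent or have a common neighbour.

\begin{lemma}\label{lem:hall}
Suppose also that $E_s$ holds. Then for every $A\subseteq W_s$, the set
\[
Y(A)=\{x\in Y_s:|C(x)\cap A|<\xi^{15}n\}
\]
has size at most $|W_s\setminus A|+4\xi^5n$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of remote vertices of $Y(A)$ that have no stray predecessor. Then $|Y(A)\setminus Z|\le\eta n/\beta+q\Delta\eta n\le\xi^5n$. For every $x\in Z$ we have $C(x)=C(x,\bv)$ for some option $\bv$.

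Keeping everything else fixed, take a uniformly random sequence $\bx=(x_1,\dots,x_k)\in V(H)^k$. Start with $U_0=\emptyset$. Given $U_t$, let
\[
Z_t=\{x\in Z:|C(x)\setminus U_t|\ge\xi^{10}n\}.
\]
If $x_{t+1}\in Z_t$, put $U_{t+1}=U_t\cup C(x_{t+1})$, and otherwise put $U_{t+1}=U_t$. The first case occurs at most $\xi^{-10}$ times. The sets $Z_t$ decrease, so
\[
\xi^{-10}\ge\sum_{t<k}\mathbb E|Z_t|/n\ge k\,\mathbb E|Z_k|/n.
\]
Thus $|Z_k|\le\xi^5n$ with probability at least $1-\xi$. By $E_s$, this happens for some fair sequence. Fix one and let $U=U_k$, which belongs to $\cU(\bx)$.

The set $U$ is a union of at most $\xi^{-10}$ sets $C(x)$ with $x\in Y(A)$, so $|U\cap A|\le\xi^5n$. By~\eqref{eq:self}, $U$ captures every vertex of $Z\setminus Z_k$. Since $U$ is fair,
\[
|Z|\le|U\cap W_s|+2\xi^5n\le|W_s\setminus A|+3\xi^5n.\qedhere
\]
\end{proof}

Assume $E_s$, and reveal the lists $L(x)$ for $x\in Y_s$. Form a bipartite graph between $Y_s$ and $W_s$ by joining $x$ to those vertices of $L(x)\cap C(x)\cap W_s$ that are safe for $x$. Suppose that every matching in it misses more than $\xi^3n$ vertices of $Y_s$. By K\"onig's theorem there are sets $Y'\subseteq Y_s$ and $A\subseteq W_s$ with no edge between them and
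\[
|Y'|>|W_s\setminus A|+\xi^3n.
\]
Consider any fixed pair $(Y',A)$ that satisfies this inequality. By Lemmas~\ref{lem:hall} and~\ref{lem:safe}, at least $\xi^3n/2$ vertices of $Y'$ have at least $\xi^{15}n/2$ safe candidates in $A$. So the probability that the pair spans no edge is at most
\[
\exp\bigl(-\tfrac12\xi^{15}\cdot\xi^{-20}\cdot\tfrac12\xi^3n\bigr)=\exp(-\xi^{-2}n/4).
\]
There are at most $4^n$ pairs. Hence, with probability at least $1-\eta$, some matching covers all but at most $\xi^3n$ vertices of $Y_s$. We use it to define $\varphi$ on the vertices it covers.

Treat the remaining vertices $x\in Y_s$ one at a time. By Lemma~\ref{lem:safe} and~\eqref{eq:reserve}, the number of unused safe vertices in $C(x)\cap R_s$ is at least
\[
(\zeta^2\xi/2-\xi^{16}-\xi^3)n\ge\xi^2n.
\]
Reveal $L'(x)$, and let $\varphi(x)$ be one of these vertices, taken from $L'(x)$ if possible. Then $x$ is stray with probability at most $\exp(-\xi^{-18})\le\eta^2$. So with probability at least $1-\eta$ the class $Y_s$ has at most $\eta n$ stray vertices.

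The total probability of failure over all classes is at most $4q\eta<1$. We therefore obtain an embedding $\varphi$ of $H-X_0$ in $G$.

\subsection{Completing the embedding}
Exactly $|X_0|$ vertices of $G$ are unused. We insert the vertices $x_0\in X_0$ one at a time. Let $B_0=C(\bu_{x_0}),B_1,\dots$ be the sets from Lemma~\ref{lem:layers}, and let $v$ be an unused vertex.

If $v\in B_0$, put $\varphi(x_0)=v$. Otherwise $v\in B_{j+1}\setminus B_j$ for some $j<\alpha^{-7}$. Choose $x\in X\setminus X_0$ that has not been moved before and has $\bu_x\in\cD(v,B_j)$. Then $v\in C(\bu_x)$, so $v$ is adjacent to the images of all neighbours of $x$. Move $x$ to $v$. This frees the old image of $x$, which lies in $B_j$, and we repeat the step with that vertex in place of $v$.

Altogether at most $(\alpha^{-7}+1)|X_0|<\sigma^3n$ vertices of $X$ are involved. So by~\eqref{eq:demand} a suitable $x$ is always available. At the end $\varphi$ is an embedding of $H$. \qed

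\section{Proof of Theorem~\ref{thm:frames}}\label{sec:frames}

\subsection{Bijumbled graphs}
Let $\cK$ consist of the cliques in which every set $J$ of at most $r-1$ entries satisfies
\begin{equation}\label{eq:good}
|N(J)|\ge\delta(p/2)^{|J|}n.
\end{equation}
This family is closed under permuting entries. Put $\theta=\delta(p/2)^{r-1}/(10r)$. Say that a vertex \emph{sees} a set $U$ if it has at least $p|U|/2$ neighbours in $U$. If $J$ satisfies~\eqref{eq:good} and $y\notin J$ sees $N(J)$, then $J\cup\{y\}$ satisfies~\eqref{eq:good}.

By Fact~\ref{fact:deg}$(i)$, a set of size at least $\theta n/p$ is seen by all but $4\eps^2p^{2r-2}n/\theta$ vertices. This is at most $2^{-r}\theta n$ when $\eps=\eps(r,\delta)$ is small. Hence:
\begin{itemize}
\item[$(\star)$] Given at most $2^r$ sets of size at least $\theta n/p$, every set of at least $2\theta n$ vertices contains at least $\theta n$ vertices that see all of them.
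\end{itemize}
Note that~\eqref{eq:good} implies $|N(J)|\ge\theta n/p$ when $|J|\le r-2$.

\begin{lemma}\label{lem:count}
Let $v\in V$, and let $U\subseteq N(v)$ have size at least $\delta pn/(10r)$. Then $\{v\}\times U^{r-1}$ contains at least $(\theta n)^{r-1}$ members of $\cK$.
\end{lemma}

\begin{proof}
Put $k_1=v$. The set $\{v\}$ satisfies~\eqref{eq:good} by the minimum degree condition. For $j=2,\dots,r$ choose $k_j$ in $U_j=U\cap N(k_2,\dots,k_{j-1})$. We require $k_j$ to see $N(J)$ for every set $J$ of at most $r-2$ earlier entries, and also to see $U_j$ if $j<r$. Then $|U_j|\ge\delta(p/2)^{j-1}n/(5r)$ throughout, so $(\star)$ leaves at least $\theta n$ choices at each step.
\end{proof}

\emph{Property~\ref{F1}.} We use Lemma~\ref{lem:order}. Fix an ordering of a set $W$ with $|W|\ge(1-\alpha)n$, and let $T$ consist of its first $t=\lfloor\delta n/(4r)\rfloor\ge\delta n/(5r)$ vertices. By $(\star)$, at least $\theta n$ vertices of $T$ see $T$. So $|\cK\cap T^r|\ge(\theta n)^r$ by Lemma~\ref{lem:count}. For $v\in T$, let $U_v$ consist of the first $\lceil\delta pn/4\rceil$ neighbours of $v$ in $W$.

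Choose a random clique as follows. With probability $rt/|W|$, take a uniform $v\in T$ and then a uniform member of $\cK\cap(\{v\}\times U_v^{r-1})$. Otherwise take a uniform member of $\cK\cap T^r$. Each clique has probability at most $3r(\theta n)^{-r}\le\alpha^{-1}n^{-r}$.

Every vertex of $T$ is an entry with probability at least $r/|W|$. This gives the condition of Lemma~\ref{lem:order} for $h\le t$. For larger $h$, let $L$ be the set of the last $|W|-h$ vertices. We must show that the expected number of entries in $L$ is at most $r|L|/|W|$. This expectation is at most $r(r-1)a/|W|$, where $a$ is the number of $v\in T$ for which $U_v$ meets $L$. If $|L|>\delta n/4$, then $a\le t\le|L|/r$. If $|L|\le\delta n/4$, we use that each such $v$ has at least $\delta pn/2$ neighbours in $L$, because $\alpha\le\delta p/4$. Fact~\ref{fact:deg}$(ii)$ then gives $a\le16\eps^2\delta^{-2}|L|\le|L|/r$, as required.

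\emph{Property~\ref{F2}.} Given two members of $\cK$, we make them agree in the positions $r,r-1,\dots,1$ in turn. Suppose that the current cliques $K,K'\in\cK$ agree in all positions after $i$. Put $U=N(k_{i+1},\dots,k_r)$, so that $|U|\ge\delta(p/2)^{r-i}n$. Call $(y_1,\dots,y_i)$ a \emph{route} from $K$ if replacing $k_1$ by $y_1$, then $k_2$ by $y_2$, and so on, gives a chain.

We claim that for any $Z\subseteq U$ with $|Z|\ge|U|/4$, at least $(\theta n)^i$ routes from $K$ have $y_i\in Z$. Write $Z_j=Z\cap N(y_1,\dots,y_{j-1})$. For $j<i$, choose $y_j$ in the common neighbourhood of the other $r-1$ current entries so that it sees $Z_j$. Choose $y_i$ in $Z_i$. In both cases, also require $y_j$ to see $N(J)$ for each set $J$ of at most $r-2$ of the other current entries. This keeps the clique in $\cK$. We have $|Z_j|\ge\delta(p/2)^{r-i+j-1}n/4$, which is at least $\theta n/p$ for $j<i$ and at least $2\theta n$ for $j=i$. So $(\star)$ gives at least $\theta n$ choices at each step, and the claim follows.

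By the claim, fewer than $|U|/4$ vertices of $U$ are the last vertex of fewer than $\theta^in^{i-1}$ routes from $K$. The same holds for $K'$. Since $|U|/2\ge\theta n$, there are at least $\theta^{2i+1}n^{2i-1}$ pairs of routes from $K$ and from $K'$ with the same last vertex. After following such a pair, the two cliques agree in position $i$ as well.

Doing this for $i=r,\dots,1$ gives two chains with a common end. Joining them gives a fixed pattern of length $r(r+1)$ with $m=\sum_i(2i-1)=r^2$. Lemma~\ref{lem:pattern} applies with $\tau=\theta^{r^2+2r}$, and $(i)$ follows.

\subsection{Robust graphs}
Let $\cK$ be the set of all ordered edges.

\emph{Property~\ref{F1}.} Let $|W|\ge(1-\alpha)n$. It suffices to find a doubly stochastic $W\times W$ matrix, supported on edges, with entries at most $\kappa=2/(gpn)$, and to divide it by $|W|$. By the max-flow min-cut theorem, such a matrix exists if
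\[
\kappa\,e(A,B)\ge|A|+|B|-|W|\qquad\text{for all }A,B\subseteq W.
\]
We may assume that $|A|\le|B|$ and $|A|+|B|>|W|$. Robustness, applied to $A$ and $B\cup(V\setminus W)$, gives $e(A,B)\ge gpn|A|-\alpha n|A|\ge|A|/\kappa$. This is enough, since $|B|\le|W|$.

\emph{Property~\ref{F2}.} Let $P$ be the transition matrix of the simple random walk on $G$, and let $\pi(v)=\deg(v)/(2e(G))$. Consider a vertex set in the bipartite double cover of $G$, with sides $A$ and $B$ where $|A|\ge|B|$. The number of edges leaving it is $\partial=e(A,V\setminus B)+e(B,V\setminus A)$. We have
\[
\partial\ge g\min\{\vol(A),\vol(V\setminus B)\}\qquad\text{and}\qquad\partial\ge|\vol(A)-\vol(B)|.
\]
So the set or its complement has volume at most $3\partial/g$. That is, the double cover has conductance $\Phi\ge g/3$. Cheeger's inequality~\cite{SJ} states that the second largest eigenvalue of a reversible chain is at most $1-\Phi^2/2$. The walk on the double cover has the eigenvalues of $P$ and their negatives. Hence all nontrivial eigenvalues of $P$ have modulus at most $1-g^2/18$.

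The function $h_u=P(u,\cdot)/\pi$ has $\pi$-mean $1$ and takes values in $[0,p^{-2}]$. By reversibility,
\[
\bigl|P^t(u,v)/\pi(v)-1\bigr|=\bigl|\langle h_u,P^{t-2}h_v\rangle_\pi-1\bigr|\le(1-g^2/18)^{t-2}p^{-2}\le\tfrac12
\]
for some odd $t=O(g^{-2}\log(2/p))$.

A stationary walk $v_0,\dots,v_{t+2}$ defines the chain
\[
(v_0,v_1),\ (v_2,v_1),\ (v_2,v_3),\ \dots,\ (v_{t+1},v_{t+2}).
\]
Its ends are any given pair of ordered edges with probability at least $\frac12(2e(G))^{-2}\ge\frac12n^{-4}$. It uses a given move at a given step with probability at most $2p^{-2}n^{-3}$. So at most $4(t+1)p^{-2}|\cF|n$ pairs are not joined by a chain of length $t+1$ avoiding $\cF$. This proves $(ii)$.

\subsection{Dense graphs}
Let $\cK$ be the set of all cliques. Any $j$ vertices have at least $n-j(1/r-\gamma)n$ common neighbours.

\emph{Property~\ref{F1}.} Fix an ordering of a set $W$ with $|W|\ge(1-\alpha)n$, and let $t=\lceil\gamma n/4\rceil$. For $j=1,\dots,r$ choose $k_j$ uniformly among the first $t$ vertices of $W\cap N(k_1,\dots,k_{j-1})$. Every clique has probability at most $t^{-r}$. For $j\ge2$, the position of $k_j$ in the ordering is at most
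\[
(j-1)(1/r-\gamma)n+t\le(j-1)|W|/r.
\]
Also $t\le|W|/r$. So if $j\ge2$ and $(j-1)|W|/r\le h\le j|W|/r$, then at least $j\ge rh/|W|$ entries lie among the first $h$ vertices. If $h<|W|/r$, then $k_1$ lies there with probability $\min\{1,h/t\}\ge rh/|W|$. Now apply Lemma~\ref{lem:order}.

\emph{Property~\ref{F2}.} To pass from $K$ to $K'$, do the following for $i=r,\dots,1$. Replace the entries in positions $1,\dots,i-1$ one after another, each by a common neighbour of $k_i'$ and the other $r-1$ current entries. There are at least $\gamma n$ choices each time. The later positions already hold $k'_{i+1},\dots,k'_r$, so we can then put $k_i'$ in position $i$. Lemma~\ref{lem:pattern} applies with $m=\binom r2$ and $\tau=\gamma^m$. This proves $(iii)$. \qed

\section{Proof of Proposition~\ref{prop:sharp}}\label{sec:sharp}

For $r=3$ by Alon~\cite{Al}, and for $r=4$ by Han, Ihringer and Van Maldeghem~\cite{HIV}, there are arbitrarily large $K_r$-free $(m,d,\lambda_0)$-graphs $F$ with $d=\Theta(m^{1-1/(2r-3)})$ and $\lambda_0=O(\sqrt d)$. Put $p=d/m$. Then $p\to0$ as $m\to\infty$, and $\lambda_0=O(p^{r-1}m)$.

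Let $t$ be large. Take a set $A$ consisting of $dt$ copies of each vertex of $F$, a set $B$ consisting of $mt$ further copies of each vertex of $F$, and one more vertex $v$. Thus $|A|=p|B|$. Join $v$ to all of $A$. Join a vertex of $A$ to a vertex of $A\cup B$ when their originals are adjacent in $F$. On $B$ place a $(p,O(\sqrt{|B|}))$-bijumbled graph of minimum degree at least $0.9p|B|$; a typical $G(|B|,p)$ will do. To obtain a prescribed large order $n$, delete fewer than $2m^2$ vertices of $B$. The resulting graph $G$ has minimum degree at least $pn/3$.

Let $A'\subseteq A$ and $B'\subseteq B$, and let the vectors $x,y\in\mathbb R^{V(F)}$ count the copies of each vertex in $A'$ and in $B'$. Then
\[
\bigl|e(A',B')-p|A'||B'|\bigr|\le\lambda_0\|x\|\|y\|\le\lambda_0t\sqrt{dm}\sqrt{|A'||B'|}=O(p^{r-1/2}n)\sqrt{|A'||B'|}.
\]
The same bound holds for two subsets of $A$. For two subsets of $B$, and for $\{v\}$ and any set, \eqref{eq:jumbled} holds with $\lambda=O(\sqrt n)$. Splitting arbitrary sets along $A$, $B$ and $\{v\}$ shows that $G$ is $(p,O(p^{r-1/2}n))$-bijumbled when $n$ is large.

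Suppose that a copy of $K_{r-1}$ lies in the neighbourhoods of both $v$ and some $u\ne v$. Then it lies in $A$, and together with $u$ it projects to a copy of $K_r$ in $F$. This is impossible. In both graphs named in the proposition, however, every vertex has a copy of $K_{r-1}$ in its common neighbourhood with some other vertex. So neither is a spanning subgraph of $G$. \qed

\section{Concluding remarks}\label{sec:concl}

Without separability the exponent must grow with $\Delta$, even for bipartite graphs. Let $\Delta\ge3$, let $p$ be small, and let $m=\lfloor\frac12(2ep)^{-\Delta/2}\rfloor$. Take a balanced $n$-vertex blow-up $G$ of a typical $G(m,p/2)$. It is $(p/2,O(p^{1/2+\Delta/4}n))$-bijumbled, and its degrees lie between $pn/4$ and $pn$. Let $H$ be the union of $\Delta$ independent random perfect matchings between two sets of size $n/2$. A fixed balanced assignment of $V(H)$ to the $m$ parts of $G$ gives an embedding with probability at most $((pn)^{n/2}/(n/2)!)^\Delta\le(2ep)^{\Delta n/2}$. There are at most $m^n$ assignments, so some such $H$ is not a subgraph of $G$.

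Theorem~\ref{thm:main} has content only for $p\ge n^{-c}$, and the value of $c$ given by our proof is very small. Some such restriction is needed. If $\Delta>4r-4$ and $p=n^{-2/\Delta}/\log n$, then a typical $G(n,p)$ satisfies the hypotheses of the theorem but contains no $K_{\Delta,\Delta}$. It would be interesting to know whether $c$ can be taken of order $1/\Delta$ for fixed $r$.

We have not shown that the exponent $r-1/2$ is sharp for $r\ge5$. The construction in Section~\ref{sec:sharp} works for every $r$ for which there are $K_r$-free $(m,pm,O(p^{r-1}m))$-graphs with $p\to0$. Their existence is a well-known open problem; see~\cite{KS,HIV}.

Finally, the embedding of $2$-factors in~\cite{HKMP} is found by a deterministic polynomial time algorithm. Our proof makes several random choices, and we have not tried to derandomise them.

\end{document}
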